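# Essential laminations, circular orders, and left orders of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that the fundamental group of a closed orientable 3-manifold with a tight essential lamination acts faithfully on the circle, with no hypothesis on the complementary regions. The same holds for laminations with orderable cataclysms. Calegari and Dunfield proved this when the guts are solid tori. It follows that integer homology spheres with such laminations are orderable, as are the double branched covers of knots with totally knotted spanning surfaces. The main step is to circularly order the boundary components of a universal cover, using a sutured hierarchy whose cusps may have any genus.

## 1 Introduction

### 1.1 The motivating conjecture

Definitions and conventions are collected in Section 2. The background to this paper is the following.

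**Conjecture 1.1** ([BGW, Juh]). *An irreducible rational homology 3-sphere is orderable if and only if it is not an L-space, and if and only if it has a co-orientable taut foliation.*

The only irreducible integer homology spheres expected to be L-spaces are $S^3$ and the Poincaré sphere, so all others should be orderable. In practice, left orders usually come from actions on the circle whose Euler class vanishes. Both methods used to order manifolds in Dunfield's census [Dun] are of this kind: one starts from a representation to $\mathrm{PSL}_2\mathbb R$, the other from Thurston's universal circle for a taut foliation.

Essential laminations generalize both taut foliations and incompressible surfaces, and one would like them to give circle actions too. Calegari and Dunfield [CD, §3] constructed such actions for atoroidal manifolds under two hypotheses. The first concerns the leaf space: the lamination is tight, or more generally has orderable cataclysms. The second concerns the complement: the guts are solid tori.

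### 1.2 Overall results

The main result removes the second hypothesis, along with atoroidality.

**Theorem 1.2.** *Suppose the closed orientable 3-manifold $Y$ contains an essential lamination all of whose cataclysms are orderable. Then $\pi_1(Y)$ is circularly orderable, and so embeds in $\mathrm{Homeo}_+(S^1)$.*

**Corollary 1.3.** *The conclusion of Theorem 1.2 holds in each of the following cases.*

(a) *$Y$ contains a tight essential lamination. This includes every Haken $Y$.*

(b) *$Y$ is hyperbolic and contains an essential lamination, tight or not, in which the fundamental group of every leaf is trivial or a maximal cyclic subgroup of $\pi_1(Y)$.*

Here are the consequences for Conjecture 1.1.

**Corollary 1.4.** *Any $Y$ as in Theorem 1.2 has an orderable finite cyclic cover. If $Y$ is an integer homology sphere, it is itself orderable. If moreover it has Heegaard genus two, it has all three properties in Conjecture 1.1.*

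Call a compact connected surface in $S^3$ with nonempty boundary *totally knotted* if it is not a disc and its exterior has incompressible boundary. It need not be orientable.

**Theorem 1.5.** *If a knot in $S^3$ bounds a totally knotted surface, then its double branched cover is orderable.*

Any band surface whose core is a graph with boundary-irreducible exterior is totally knotted. Twisting the bands gives covers with arbitrarily large first homology.

### 1.3 Ordering the boundary of a complementary region

The leaf space of a lamination branches at each complementary region. To get a circle action, one needs a circular order on the branches there. For a solid torus, one reads it off a meridian. In general there is no evident order, and most of this paper is spent proving:

**Theorem 1.6.** *Let $C$ be a compact irreducible orientable 3-manifold with nonempty incompressible boundary, or the completion of a complementary region of an essential lamination. Then the set of boundary components of its universal cover has a $\pi_1(C)$-invariant circular order.*

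The idea is to treat each boundary component as a cusp, whatever its genus. A properly embedded surface then circularly orders the cusps that it meets. Sections 3 and 4 cut $C$ into balls along surfaces that use as few ideal triangles as possible. In a ball, this minimality is the cut condition for a network flow, and the flow orders the cusps (Section 5). Section 6 glues the orders back together.

### 1.4 Earlier work

Boyer, Gordon, and Hu [BGH] proved that irreducible toroidal integer homology spheres, and cyclic branched covers of prime satellite knots, are orderable. Ba and Clay [BaC] circularly ordered many graph manifolds and related circular orders to cyclic covers.

The passage from orders at branch points to a circle action is due to Calegari and Dunfield; Section 7 gives a self-contained version. The choice of decomposing surfaces follows Gabai [Gab], and the termination argument is modeled on Scharlemann's [Sch]. For torus cusps, Lackenby [Lac] built taut ideal triangulations from hierarchies, and Frankel, Schleimer, and Segerman [FSS] studied the circular orders compatible with them. The gluing argument is in the spirit of Bludov and Glass [BG].

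### 1.5 Open questions

These results fall short of Conjecture 1.1. Outside genus two, they produce orders but no taut foliations and no information about Floer homology. I also do not know whether the hypothesis on cataclysms can be dropped from Theorem 1.2.

## 2 Terminology and conventions

All 3-manifolds are connected and oriented. A closed 3-manifold is *orderable* when its fundamental group is nontrivial and left-orderable. In the proofs, the trivial group counts as left-orderable. A compact irreducible 3-manifold with nonempty boundary has left-orderable fundamental group [BRW].

A *circular order* on a set $X$ is a function $c\colon X^3\to\{0,\pm1\}$ that vanishes exactly on triples with a repeated entry and satisfies
$$c(y,z,w)-c(x,z,w)+c(x,y,w)-c(x,y,z)=0.$$
A countable group $G$ with a left-invariant circular order embeds in $\mathrm{Homeo}_+(S^1)$. If the Euler class of the order vanishes in $H^2(G;\mathbb Z)$, then $G$ is left-orderable. See [BaC, §§1–2].

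A *gap* of $X$ is a linear order on $X$ that induces $c$. Think of it as the place where the circle has been cut. An extension of $c$ to a larger set is specified by giving the gap in which each new point lies, together with a linear order on the new points in each gap. This proves the first lemma below. Subscripts denote stabilizers, and a subgroup $L\le\Gamma$ is *convex* if $\Gamma/L$ has a $\Gamma$-invariant linear order.

**Lemma 2.1.** *Let $\Gamma$ act on a circularly ordered set $X$, let $\kappa$ be a gap, and let $L$ be convex in $\Gamma_\kappa$. Then the order extends invariantly to $X\sqcup\Gamma/L$, with $\gamma L$ in the gap $\gamma\kappa$ and with any prescribed invariant order on $\Gamma_\kappa/L$.*

**Lemma 2.2.** *Suppose $\gamma$ preserves a circular order and has a fixed point. If $\gamma^k$ fixes $x$ for some $k\neq0$, then $\gamma$ fixes $x$.*

*Proof.* The complement of the fixed point has a $\gamma$-invariant linear order. ∎

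A subgroup is *root-closed* if it contains every element that has a nonzero power in it.

**Lemma 2.3** (see [ADS]). *A root-closed infinite cyclic subgroup $\langle h\rangle$ of an orientable surface group is convex.*

*Proof.* This is clear if the group is abelian. Otherwise $\langle h\rangle$ is the centralizer of $h$, so its cosets correspond to the conjugates of $h$. Order these by a bi-invariant order on the surface group. ∎

For essential laminations see [GO]. If $\Lambda\subset Y$ is essential, then $\widetilde Y\cong\mathbb R^3$ and the leaves of $\widetilde\Lambda$ are properly embedded planes. A *half-space* is the closure of one side of such a leaf.

A *cataclysm* is an open set $U\subset\widetilde Y$ which is the union of a strictly increasing sequence of half-spaces and has at least two leaves in its frontier. (In [CD], the word refers to this set of leaves.) It is *orderable* if these leaves have a linear order invariant under the stabilizer of $U$. The lamination is *tight* if it has no cataclysms, that is, if its leaf space is Hausdorff.

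## 3 Taut patterns

### 3.1 Ideal surfaces

An *ideal surface* is a compact oriented surface $S$ with finitely many disjoint arcs in $\partial S$, called *sides*. The remaining arcs and circles of $\partial S$ are its *cusps*. Its *area* is
$$a(S)=\#\{\text{sides}\}-2\chi(S).$$
A disc with $k$ sides is a *$k$-gon* and has area $k-2$. The connected surfaces of negative area are the sphere, the 0-gon, and the monogon. Those with boundary and zero area are the bigon and the annulus without sides. Write $a^+(S)$ for the total area of the components of nonnegative area.

An arc with ends on cusps is *essential* if it does not cut off a monogon. When we cut along arcs and circles, the arcs become sides and the circles become cusps. This preserves area. Cutting along disjoint essential arcs and circles creates no negative components.

Suppose $S$ is connected, has boundary, and has $a(S)\geq0$. Then essential arcs cut it into triangles and bigons. The set $\mathcal C(S)$ of cusps of its universal cover is circularly ordered by the orientation. If $a(S)=0$, it has two elements. If $a(S)>0$, a finite-area hyperbolic structure with geodesic sides realizes $\mathcal C(S)$ as a subset of $\partial\mathbb H^2$.

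### 3.2 Patterns

Let $N$ be compact and irreducible. A *pattern* on $N$ is a decomposition $\partial N=R\cup H_+\cup H_-$ into compact surfaces with disjoint interiors such that:

* $R$ is nonempty and its components are $\pi_1$-injective in $N$;
* $H_+\cap H_-$ is a finite set of properly embedded arcs in the surface $H=H_+\cup H_-$, called *sutures*;
* with the sutures as sides, each component of $H_\pm$ has nonempty boundary and nonnegative area.

Give $H_+$ the boundary orientation and $H_-$ the opposite one.

An oriented properly embedded surface is *admissible* if it meets $H$ in essential arcs of $H_+$ and $H_-$. These arcs are its sides. A properly embedded surface is *horizontal* if it is the frontier of a compact submanifold $W$ with $W\cap H=H_+$. Its sides are the sutures, and a small isotopy makes it admissible.

The pattern is *taut* if:

**(T1)** there is no admissible monogon;

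**(T2)** $a(H_+)=a(H_-)\le a^+(S)$ for every horizontal surface $S$.

In a taut pattern, a negative component of an admissible surface is a sphere or a disc with boundary in $R$. It is therefore zero in $H_2(N,R)$ and can be discarded.

Let $V$ be the set of components of the preimage of $R$ in $\widetilde N$. A $\pi_1(N)$-invariant circular order on $V$ is *compatible* if, for each component $F$ of $H_\pm$ and each lift $\widetilde F\to\widetilde N$, the map $\mathcal C(F)\to V$ is injective and order-preserving.

**Theorem 3.1.** *Every taut pattern has a compatible circular order.*

A *triangulation* $E$ of the pattern consists of the sutures together with disjoint essential arcs that cut $H$ into triangles and bigons, called *faces*. Compatibility can be checked on any one triangulation: each lifted edge must have distinct ends, and each lifted triangle must be positively ordered. To see this, build up $\widetilde F$ one triangle at a time. Each new vertex lands between two consecutive old ones.

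For the rest of this section, the pattern is taut.

**Lemma 3.2.** *If the frontier $S$ of $W\subset N$ is admissible, then*
$$|a(W\cap H_+)-a(W\cap H_-)|\le a^+(S).$$

*Proof.* Add a collar of $H_+$ to $W$ and remove a collar of $H_-$. The new frontier is horizontal. It is obtained by gluing $H_+\setminus W$ and $H_-\cap W$ to $S$ along the sides of $S$. The added pieces have nonnegative area, and the negative components of $S$ have no sides. So (T2) gives
$$a(H_+)\le a^+(S)+a(H_+\setminus W)+a(H_-\cap W).$$
This is one of the two inequalities. For the other, use the complement of $W$. ∎

### 3.3 Minimizing area

Fix a triangulation $E$, and let $R_E$ be the union of $R$ with thin bands along the edges. An *$E$-surface* is an admissible surface whose sides run along the bands.

The complement of $R_E$ in $\partial N$ is a union of discs. By duality, every class in $H_2(N,R_E)$ is represented by an $E$-surface, and the map $H_2(N,R_E)\to H_2(N,\partial N)=H^1(N)$ is onto. Let $\|y\|$ be the least value of $a^+$ on $E$-surfaces representing $y$. Put $\eta=[H_+]$.

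We will surger surfaces along discs, and along monogons whose cusp lies in $R$. These operations preserve the homology class and do not increase $a^+$. Indeed, the first lowers area by 4 and its pieces have area at least $-4$. The second lowers area by 2 and its pieces have area at least $-2$.

**Lemma 3.3.** *We have $\|y+y'\|\le\|y\|+\|y'\|$, and $\|n\eta\|=n\,a(H_+)$ for $n\ge0$.*

*Proof.* Choose minimizers $S,S'$ that are transverse, have no negative components, have disjoint sides, and have as few components of intersection as possible. Suppose an arc or circle of intersection were inessential in one of them. Surgering the other along an innermost monogon or disc would then reduce the intersection. So cutting along $S\cap S'$ gives pieces of nonnegative area. Their oriented sum represents $y+y'$ and has $a^+=a(S)+a(S')$.

For the second claim, only the lower bound needs proof, and we may assume $a(H_+)>0$. Let $S$ represent $n\eta$. Intersection with $S$ defines a locally constant function $f\colon N\setminus S\to\mathbb Z$. Away from the bands, it equals $0$ on $H_-$ and $n$ on $H_+$. Apply Lemma 3.2 to the regions $\{f\ge j\}$ for $1\le j\le n$, and add. ∎

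Call an $E$-surface $T$ *good* if it has no negative components and
$$\|[T]+\eta\|=a(T)+a(H_+).$$
The inequality $\le$ always holds.

**Lemma 3.4.**

(a) *Every class in $H^1(N)$ is dual to a good surface.*

(b) *Every component of a good surface is good.*

(c) *Suppose $T$ is good and $T^*$ is a homologous $E$-surface with $a^+(T^*)\le a(T)$. Then equality holds, and $T^*$ is good once its negative components are discarded.*

*Proof.* For (a), lift the class to $y\in H_2(N,R_E)$. By Lemma 3.3, the integers $\|y+n\eta\|-n\,a(H_+)$ for $n\geq 0$ are at least $-\|{-y}\|$. Choose $n$ to minimize them, and take a minimizer for $y+n\eta$.

For (b), write $T=T_1\sqcup T_2$. Then
$$\|[T_1]+\eta\|\ge\|[T]+\eta\|-a(T_2)=a(T_1)+a(H_+).$$

Part (c) follows from $\|[T]+\eta\|\le a^+(T^*)+a(H_+)$. ∎

## 4 Cutting a taut pattern

### 4.1 Tautness is preserved

Let $T$ be a connected good surface that is $\pi_1$-injective, nonseparating, and has boundary. Cut $N$ along $T$ to get an irreducible manifold $N'$. Let $T_+$ be the copy of $T$ that has the boundary orientation, and let $T_-$ be the other copy.

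Let $R'$ be $R$ cut along the cusps of $T$. Let $H'_\pm$ be the union of $T_\pm$ with the pieces of $H_\pm$. This is a pattern, because the cusp circles of $T$ are essential and area is additive.

**Lemma 4.1.** *The pattern on $N'$ is taut.*

*Proof.* A horizontal surface $S\subset N'$ is, after a small isotopy, an $E$-surface in $N$ representing $[T]+\eta$. Hence
$$a^+(S)\ge a(T)+a(H_+)=a(H'_\pm),$$
which is (T2).

For (T1), suppose an admissible monogon has its side $e$ in a component $F$ of $H'_\pm$. If $a(F)>0$, push $H'_\pm$ into $N'$ and surger it along the monogon. This cuts $F$ along $e$ and lowers the area by 1 at each copy of $e$. So $a^+$ strictly decreases, contradicting (T2).

If $a(F)=0$, then all essential arcs in $F$ are isotopic. When $F$ contains a piece of $H$, move $e$ into that piece. When $F$ is a bigon $T_\pm$, slide $e$ across a suture into $H$. Both cases contradict (T1) for $N$. The remaining case is that $F=T_\pm$ is an annulus. Surgery then turns $T$ into a disc with boundary in $R$, which is impossible because $T$ is nonseparating. ∎

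### 4.2 Complexity

Let $h(N)$ be the largest number of disjoint, pairwise nonparallel, closed incompressible surfaces of positive genus in $N$. It is finite by Kneser–Haken finiteness, and it is zero exactly when $N$ is a handlebody.

For a handlebody, consider systems of disjoint discs that cut $N$ into balls, miss the sutures, and meet $H$ in arcs. Record the number of these arcs on each disc, in nonincreasing order. Let $d(N)$ be the lexicographically least such list. The *complexity* of the pattern is $h(N)$, followed by $d(N)$ when $h(N)=0$. Complexities are well-ordered.

**Proposition 4.2.** *If $N$ is not a ball, there are a triangulation $E$ and a surface $T$ as in Section 4.1 such that:*

(a) *every essential loop in $T_\pm$ that is homotopic in $N'$ into $R'$ is homotopic in $T$ into a cusp;*

(b) *$N'$ has smaller complexity than $N$.*

*Proof.* Suppose first that $N$ is a handlebody. Put $Q=\partial N$, and fix a disc system $\mathcal D$ realizing $d(N)$. Its sides are essential, since an outermost inessential side could be pushed into $R$. Choose $E$ so that $\mathcal D$ is an $E$-surface.

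Otherwise, $N$ is obtained by adding 1-handles to a possibly disconnected manifold $K$ whose boundary is incompressible and contains no spheres. Let $Q$ be a component of $\partial K$, put $\mathcal D=\emptyset$, and choose any $E$.

In both cases, $H^1(N)\to H^1(Q)$ is nonzero. Call a connected good surface a *candidate* if its dual class is nonzero on $Q$. Candidates exist by Lemma 3.4. They are nonseparating, and they have boundary because loops in $Q$ are homotopic into $\partial N$. Choose a candidate $T$ that lexicographically minimizes
$$\big(a(T),\ \mathrm{genus}(T),\ |T\cap\mathcal D|\big).$$
Whenever Lemma 3.4(c) applies to a surface $T^*$, some component of $T^*$ is again a candidate.

*Injectivity.* A compression lowers area by 4, but by Lemma 3.4(c) it cannot lower $a^+$. It would therefore have to turn $T$ into two 0-gons, giving $[T]=0$. So $T$ is incompressible, and hence $\pi_1$-injective.

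*Proof of (a).* Let $T_0$ be $T_+$ minus a collar of its boundary; the case of $T_-$ is the same. A homotopy from an essential loop in $T_0$ into $R'$ is an essential singular annulus in the pair $(N',T_0\cup R')$. By the characteristic pair theorem [JS], it deforms into an embedded $I$-bundle pair or Seifert pair.

We obtain a connected $\pi_1$-injective subsurface $\Sigma\subset T_0$ carrying the loop, and an embedded product $\Sigma\times I$ running from $\Sigma$ to $R'$. In the Seifert case, $\Sigma$ is an annulus and the product is a neighborhood of a vertical annulus.

The surface $T^*=(T\setminus\Sigma)\cup(\partial\Sigma\times I)$ is homologous to $T$. It has no negative components, and its area is $a(T)+2\chi(\Sigma)$. So $\Sigma$ is an annulus by Lemma 3.4(c). If $\Sigma$ is nonseparating, then $T^*$ has smaller genus. If $\Sigma$ separates and is not parallel to a cusp, then both components of $T^*$ have smaller area. By minimality, $\Sigma$ is parallel to a cusp.

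*Proof of (b) when $h(N)>0$.* Take a system of surfaces realizing $h(N')$. They are incompressible in $N$. They remain nonparallel there, since $T$ meets $\partial N$ and so cannot lie in a product region between two of them. They can be isotoped into the interior of $K$. None is parallel to $Q$, because the class dual to $T$ vanishes on each of them. Adding a copy of $Q$ shows that $h(N')<h(N)$.

*Proof of (b) for a handlebody.* The sides of $T$ and $\mathcal D$ are disjoint, so arcs of $T\cap\mathcal D$ end in $R$. Suppose a component of $T\cap\mathcal D$ cuts off a 0-gon, monogon, or bigon from $\mathcal D$, and surger $T$ along an innermost one. In the bigon case, this cuts $T$ along an arc and gives it two new sides in a band. Area and homology class are unchanged, and no monogon appears, by (T1). In every case we get a candidate with no larger area or genus and with fewer intersections, a contradiction.

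Thus every component of $T\cap\mathcal D$ is an arc dividing its disc into two polygons of positive area. The pieces of $T$ cut along $\mathcal D$ are $\pi_1$-injective and lie in balls, so they are discs. Hence the pieces of $\mathcal D$ cut $N'$ into balls.

If $T$ meets $\mathcal D$, each disc that it meets has been replaced by discs with fewer sides. If $T$ misses $\mathcal D$, then $\mathcal D$ cuts the connected manifold $N'$ into at least two balls, so one disc can be dropped. Either way $d(N')<d(N)$. ∎

## 5 Ordering the cusps of a ball

**Proposition 5.1.** *Theorem 3.1 holds when $N$ is a ball.*

*Proof.* We may assume $H\ne\emptyset$, so that $R$ is a union of discs. Choose a triangulation and collapse these discs. This gives a cell structure on the sphere with vertex set $V$.

Put $s(f)=\pm1$ for a triangle $f$ in $H_\pm$, and $s(f)=0$ for a bigon. Then $\sum_f s(f)=0$ by (T2).

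Let $\mathcal A$ be a nonempty proper set of faces, and let $k>0$ be the number of edges separating it from the other faces. The corresponding subsurface of $\partial N$ is bounded by curves that run once along each of these edges and otherwise lie in $R$. Span the curves by disjoint discs, having $k_1,k_2,\dots$ sides. Lemma 3.2 gives
$$\Big|\sum_{f\in\mathcal A}s(f)\Big|\le\sum_i\max(k_i-2,0)<k.$$

By the max-flow min-cut theorem [Gal], a finite graph carries a flow with prescribed divergences of total zero provided that no vertex set has total divergence exceeding the capacity of its boundary. Apply this to the dual graph, with capacities slightly less than $1/2$. We get an antisymmetric function $\omega$ on oriented edges with
$$|\omega(e)|<\tfrac12,\qquad \omega(\partial f)=-\tfrac12s(f),$$
where the faces have the boundary orientation.

The numbers $\omega(e)+\frac12$ lie in $(0,1)$. Their sum is 1 around a bigon or a triangle of $H_+$, and 2 around a triangle of $H_-$. Modulo 1 they form a cocycle on the sphere, so they are the increments of a map $\theta\colon V\to\mathbb R/\mathbb Z$.

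The ends of each edge have different images under $\theta$. A triangle is positively ordered when its increments sum to 1, and negatively ordered when they sum to 2. Since $H_-$ has the opposite of the boundary orientation, every triangle is positive in its own orientation. A small perturbation makes $\theta$ injective and gives a compatible order. ∎

## 6 Gluing circular orders

**Proposition 6.1.** *Let $T$ and $N'$ be as in Proposition 4.2. If $N'$ has a compatible circular order, then so does $N$.*

Together with Lemma 4.1 and Propositions 4.2 and 5.1, this proves Theorem 3.1 by induction on complexity. The rest of this section proves the proposition.

### 6.1 The tree of pieces

The lifts of $T$, called *walls*, cut $\widetilde N$ into a tree of pieces. Fix a piece $P$, with stabilizer $G'=\pi_1(N')$ and circularly ordered cusp set $V'$.

Choose walls $\widetilde T_\pm\subset\partial P$ covering $T_\pm$, with stabilizers $A$ and $B$ respectively. Choose $t\in G=\pi_1(N)$ with $t\widetilde T_+=\widetilde T_-$. Then $B=tAt^{-1}$, and $G$ is generated by $G'$ and $t$.

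By compatibility, the cusps of $\widetilde T_\pm$ form subsets $C_\pm\subset V'$, and $t\colon C_+\to C_-$ preserves the order.

Each $v\in V$ is cut by the walls into a connected graph of subsurfaces. This graph maps to the tree of pieces. The map is locally injective, because distinct cusps of a wall give distinct points of $V'$. Hence the map is injective, and we may regard $V'$ as a subset of $V$.

Each face of $E$ survives in $H'$, apart from thin bigons along its edges. So it suffices to extend the order on $V'$ to a $G$-invariant order on $V$.

We use the following facts, and their analogs for $B$ and $C_-$.

1. *The stabilizer in $A$ of a gap of $C_+$ is cyclic.* If $a(T)=0$, then $A$ is itself cyclic. Otherwise the stabilizer is a torsion-free Fuchsian group fixing a point of $\partial\mathbb H^2$.

2. *If $c\in C_+$ and $A_c\neq1$, then $A_c$ is cyclic and root-closed in $G'_c$.* Indeed, it is generated by a boundary curve of a component of $R'$.

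3. *A nontrivial element of $A$ that fixes a point of $V'$ also fixes a point of $C_+$.* This is Proposition 4.2(a).

Each $y\in V\setminus V'$ lies behind a unique wall of $P$. After translating by $G'$, that wall is $\widetilde T_-$ or $\widetilde T_+$. The two cases are symmetric, so consider the first. Then $x=t^{-1}y$ is one step closer to $P$ in the tree, and $x\notin C_+$. Call the orbit $G'x$ the *parent* of $G'y$. An element of $G'$ that fixes $y$ must preserve $\widetilde T_-$, so
$$G'_y=B_y=tA_xt^{-1}.$$

Two consequences will be needed. First, an orbit with nontrivial stabilizers has a parent with nontrivial stabilizers. Second, by fact 3 and induction on the distance to $P$, a nontrivial element of $G'$ that fixes a point of $V$ also fixes a point of $V'$.

### 6.2 Adding one orbit

We add the $G'$-orbits to $V'$ one at a time, with each parent before its children. We first add all orbits with nontrivial stabilizers, in a sequence, and then all free orbits.

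At each stage we have a subset $\Omega\subset V$ with a $G'$-invariant circular order. We require that $t$ preserve the order as a map from $D_+=\Omega\cap t^{-1}\Omega$ to $D_-=tD_+$. Initially $D_\pm=C_\pm$.

Suppose the next orbit is $G'y$, with $y=tx$ as above. For any $u\notin C_+$, one of $u$ and $tu$ is the parent of the other. Since $\Omega$ is closed under taking parents, adding $G'y$ enlarges $D_+$ by exactly $Ax$ and $D_-$ by exactly $By$.

Use $t$ to transport the order on $D_+\cup Ax$ to a $B$-invariant order on $D_-\cup By$. Call this the *target order*. We must extend the order on $\Omega$ invariantly to $\Omega\cup G'y$ so that it agrees with the target order.

**Case 1: $G'_y\ne1$.** Take a nontrivial element of $A_x$. It fixes a point of $V'$, and hence, by fact 3, some $c\in C_+$. Lemma 2.2 gives $A_c\subset A_x$. The group $A_x$ is cyclic by fact 1, so Lemma 2.2 also gives $A_x\subset A_c$. Thus
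$$G'_y=B_{tc}=\langle g\rangle,$$
where $g$ represents a cusp circle of $T$.

I claim that in the target order, $y$ has an immediate neighbor $z\in D_-$ that is fixed by $g$. At this stage, $D_-\setminus C_-$ consists of finitely many $B$-orbits, all with nontrivial stabilizers.

If $a(T)=0$, then $B=\langle g\rangle$ fixes $D_-$ pointwise by Lemma 2.2. So $D_-$ is finite and the claim holds.

If $a(T)>0$, then $g$ is parabolic. So $y$ lies in one of the two gaps of $C_-$ adjacent to $tc$, and the stabilizer of this gap in $B$ is $\langle g\rangle$. Every point of $D_-$ in this gap is fixed by a power of $g$, and hence by $g$. Distinct such points therefore lie in distinct $B$-orbits, so there are finitely many. One of them, or $tc$, is the required neighbor.

Next, $\langle g\rangle$ is root-closed in $G'_z$. Indeed, an element of $G'_z$ with a nontrivial power in $\langle g\rangle$ fixes $tc$ by Lemma 2.2, and so lies in $\langle g\rangle$ by fact 2. The group $G'_z$ is an orientable surface group if $z\in V'$, and is cyclic otherwise. By Lemma 2.3, $\langle g\rangle$ is convex in $G'_z$.

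Apply Lemma 2.1 to insert $y$ in the gap of $\Omega$ adjacent to $z$, on the side prescribed by the target order. This gap has stabilizer $G'_z$. Every point of $By$ now lies in the correct gap of $D_-$. No two points of $By$ share a gap, since an element of $B$ fixing the gap of $y$ lies in $\langle g\rangle$. So the new order agrees with the target order.

**Case 2: $G'_y=1$.** Let $\kappa$ be the gap of $D_-$ that contains $y$ in the target order. Let $\hat\kappa$ be the gap of $\Omega$ that lies in $\kappa$ and comes after all points of $\Omega$ in $\kappa$. Then $B_\kappa\subset G'_{\hat\kappa}$.

The group $B_\kappa$ is cyclic by fact 1. The target order on $B_\kappa y$ is a left order on this cyclic group. Choose any left order on $G'_{\hat\kappa}$, and reverse it if necessary so that the two agree on $B_\kappa$.

Insert $G'y$ at $\hat\kappa$ by Lemma 2.1. The points of $By$ lie in the correct gaps of $D_-$, and in the correct order within each gap.

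The union of all these orders is a circular order on $V$ preserved by $G'$ and by $t$. This proves Proposition 6.1 and Theorem 3.1. ∎

## 7 Essential laminations

### 7.1 Complementary regions

*Proof of Theorem 1.6.* If $C$ is compact, the pattern with $R=\partial C$ and $H=\emptyset$ is taut, and Theorem 3.1 applies.

A noncompact complementary region is a compact manifold with $I$-bundles attached along vertical annuli. It is irreducible, and its boundary is incompressible and end-incompressible [GO]. Exhaust it by compact connected submanifolds $N_1\subset N_2\subset\cdots$ whose frontiers are vertical annuli and whose complementary components are noncompact $I$-bundles.

Each $N_i$ is irreducible, and $R_i=N_i\cap\partial C$ is $\pi_1$-injective. If a frontier annulus is compressible, its boundary circles bound discs in $R_i$. Then $N_i=D^2\times I$, so $C$ is an $I$-bundle and there are only two boundary planes to order. Assume from now on that the frontier annuli are incompressible.

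Give $N_i$ the pattern with $R=R_i$, with $H_+$ the frontier annuli, and with $H_-=\emptyset$. Condition (T2) holds because $H$ has area zero.

Suppose there were an admissible monogon. It would extend along a vertical strip in the adjacent $I$-bundle to a properly embedded half-plane. The boundary line of this half-plane crosses a boundary circle of the annulus exactly once, so it cannot bound a half-plane in $\partial C$. This contradicts end-incompressibility, so (T1) holds.

Theorem 3.1 now orders the cusp set $V_i$ of $N_i$. The lifted annuli cut $\widetilde C$ into a tree of pieces. In each adjacent piece, the two boundary lines of a lifted annulus lie on different cusps. As in Section 6.1, it follows that $V_i$ embeds in the set of boundary planes of $\widetilde C$.

The sets $V_i$ exhaust the boundary planes, and the groups $\pi_1(N_i)$ exhaust $\pi_1(C)$. Pass to a subsequence along which the order of each triple stabilizes. The limit is an invariant circular order. ∎

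### 7.2 Junctions

Let $\Lambda$ be as in Theorem 1.2, and put $G=\pi_1(Y)$. If $\Lambda$ is a foliation, first split open a leaf, which does not affect the cataclysms. Choose $p\in\widetilde Y\setminus\widetilde\Lambda$ and let $X=Gp$.

A *junction* is a complementary region of $\widetilde\Lambda$ or a cataclysm. Its *branches* are defined as follows.

* For a region, they are the half-spaces beyond its boundary leaves and the individual points of $X$ inside it.
* For a cataclysm $U$, they are the half-spaces beyond its frontier leaves and $U$ itself.

In both cases, the branches partition $X$.

**Lemma 7.1.** *Any three distinct points $x,y,z\in X$ lie in three different branches of a unique junction. The branch of $x$ contains every half-space that contains $x$ and misses $y$ and $z$.*

*Proof.* Two half-spaces are nested, or disjoint, or cover $\widetilde Y$. So the half-spaces containing $x$ and missing $y$ and $z$ are nested. Let $A_x$ be their union.

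For existence, define $J$ in three cases.

* If $A_x$ is empty, let $J$ be the region containing $x$.
* If the family is nonempty and has no largest member, let $J=A_x$.
* If $A_x$ is a half-space, look at the other side of its boundary leaf. Either a region $J$ lies there, or leaves accumulate there. In the latter case, the half-spaces beyond those leaves increase to an open set $J$.

Define the branches of $J$ as above. The branch of $x$ is $A_x$ or $\{x\}$. Suppose $y$ and $z$ lay in the same branch. Then some half-space disjoint from the branch of $x$ would contain both. The opposite half-space would contain $x$, miss $y$ and $z$, and not lie in $A_x$. This is impossible. So the three branches are different, and in particular $J$ is a junction.

Now let $J$ be any junction separating the three points, and let $Z$ be a half-space containing $x$ and missing $y$ and $z$. By the trichotomy above, $Z$ is disjoint from the branches of $y$ and $z$.

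Suppose $Z$ is not contained in the branch of $x$. If $J$ is a region, then $Z$ contains its closure. If $J$ is a cataclysm, then $Z$ contains all but finitely many of the leaves in a defining sequence, and hence all the frontier leaves. Either way $Z$ meets the branch of $y$ or of $z$, a contradiction.

So the branch of $x$ is $A_x$, or $\{x\}$ if $A_x$ is empty. This branch determines $J$ as in the three cases above. ∎

*Proof of Theorem 1.2.* First we circularly order the branches of every junction, $G$-equivariantly.

For a cataclysm, put $U$ before the linearly ordered frontier leaves. For a region, order the boundary leaves by Theorem 1.6. The points of $X$ in the region, if there are any, form one free orbit of its stabilizer. Insert them by Lemma 2.1 in a gap adjacent to a boundary leaf. The stabilizer of that gap is an orientable surface group, and so is left-orderable.

For distinct $x,y,z\in X$, let $c(x,y,z)$ be the order of their branches at the junction $J$ of Lemma 7.1. This function is $G$-invariant and alternating. It remains to check the cocycle identity for a fourth point $w$.

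If $w$ lies in a fourth branch of $J$, the identity holds at $J$. Otherwise we may assume that $w$ lies in the branch of $z$, so that
$$c(x,y,w)=c(x,y,z).$$
Some half-space in that branch contains both $z$ and $w$. The opposite half-space contains $x$ and $y$ and misses $z$ and $w$. By Lemma 7.1, $y$ lies in the branch of $x$ at the junction of $x,z,w$. Thus
$$c(y,z,w)=c(x,z,w),$$
and the identity follows.

Since $X$ is a free orbit, $c$ is a left-invariant circular order on $G$. ∎

### 7.3 Ordering cataclysms

*Proof of Corollary 1.3.* Part (a) is immediate. A closed incompressible surface is a tight lamination because its lifts are locally finite.

For (b), let $K$ be the stabilizer of a cataclysm $U$. The frontier of $U$ is closed and has countably many leaves. If $K$ had finite index, the frontier would project to a compact lamination with countably many leaves. Such a lamination has a compact leaf, contrary to hypothesis. So $K$ has infinite index.

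The stabilizer $L\le K$ of a frontier leaf is cyclic and root-closed. By a theorem of Antolín, Dicks, and Šunić [ADS], $L$ is convex in $K$ provided that, for every finite nonempty $S\subset K\setminus L$, the group $\Gamma=\langle S,L\rangle$ has a proper convex subgroup containing $L$.

If $\Gamma$ is cyclic, then $L=1$ and this is clear. Otherwise, a compact core of the cover corresponding to $\Gamma$ has negative Euler characteristic, since $Y$ is closed and hyperbolic. Hence $b_1(\Gamma)\ge2$, and some epimorphism $\Gamma\to\mathbb Z$ kills $L$. Its kernel is the required subgroup.

Thus each $K$-orbit of frontier leaves has an invariant linear order. Placing the orbits one after another shows that $U$ is orderable. ∎

## 8 From circular orders to left orders

*Proof of Corollary 1.4.* By [BaC, Theorem 1.1], a closed orientable irreducible 3-manifold with circularly orderable fundamental group has a finite cyclic cover with left-orderable fundamental group.

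Since $Y$ is aspherical, $H^2(\pi_1(Y);\mathbb Z)=H^2(Y;\mathbb Z)$. For an integer homology sphere this group is zero, so the Euler class vanishes and $Y$ is orderable.

Finally, Li [Li] proved that an irreducible orderable manifold of Heegaard genus two has a co-orientable taut foliation. Such a manifold is not an L-space [OS, Bow, KR]. ∎

*Proof of Theorem 1.5.* Let $N$ be the exterior of the surface. Loops in $N$ have even linking number with the knot. So the double branched cover $Y$ consists of two copies of $N$, glued along their boundary and exchanged by the covering involution $\tau$. Hence $Y$ is irreducible, and the common boundary is a tight essential lamination $\Lambda$.

Let $\Gamma$ be the group of all lifts of $1$ and $\tau$ to $\widetilde Y$. It preserves $\widetilde\Lambda$ and acts freely on its complement. It permutes the complementary regions transitively, with stabilizer $\pi_1(N)$. The proof of Theorem 1.2 therefore applies with $X=\Gamma p$, and gives a circular order on $\Gamma$.

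The restriction of this order to $\pi_1(Y)$ has a $\tau$-invariant Euler class
$$e\in H^2(Y;\mathbb Z)\cong H_1(Y;\mathbb Z).$$
For the double branched cover of a knot, this group has odd order and $\tau$ acts on it by $-1$. So $e=0$, and $Y$ is orderable. ∎
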